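\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\on}{\operatorname}
\newcommand{\cG}{\check G}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\IndCoh}{\on{IndCoh}}
\newcommand{\D}{\on{DMod}}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\LS}{\on{LS}}
\newcommand{\Loc}{\on{Loc}}
\newcommand{\Fun}{\on{Fun}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\Sect}{\on{Sect}}
\newcommand{\Vect}{\on{Vect}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bH}{\mathbf H}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bX}{\mathbf X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}

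\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{pr}[subsubsection]{Proposition}
\newtheorem{lm}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[subsubsection]{Definition}
\newtheorem{ex}[subsubsection]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Spectral decomposition of automorphic D-modules with wild ramification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the generalized vanishing conjecture for bounded Hecke kernels acting on D-modules on the moduli of $G$-bundles with arbitrary level structure. When the local parameters range over a non-resonant family, tame or wild, we extend the Hecke action to an action of quasi-coherent sheaves on the stack of de Rham local systems on the open curve. The variation of these local systems is not restricted, and the stack is not algebraic.
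\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic zero and $G$ is a connected semisimple group with Langlands dual $\cG$. We fix a smooth projective connected curve $X$ of genus $g$ and a non-empty finite set $S\subset X$, and put $U=X\setminus S$.

\subsubsection{Spectral decomposition}
Hecke functors make $\D(\Bun_G)$ a module over a symmetric monoidal category assembled from copies of $\Rep(\cG)$, one for each point of $X$. That category maps to $\QCoh(\LS_{\cG}(X))$. The generalized vanishing theorem of Drinfeld and Gaitsgory \cite{Ga1} says that the kernel acts by zero, so that $\QCoh(\LS_{\cG}(X))$ itself acts. This is the automorphic-to-spectral direction of the geometric Langlands correspondence.

With level structure at $S$ one expects the same statement for $\LS_{\cG}(U)$. F\ae rgeman \cite{Fa} proves it for tame ramification with fixed exponents, granting a tame factorizable Satake functor announced jointly with Bogdanova. For deeper level, Hecke eigensheaves are attached to individual opers in \cite{Zhu}. To our knowledge, no spectral decomposition has been established in the wild case.

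\subsubsection{The local counterpart}
Bogdanova \cite{Bo} approaches spectral decomposition on the punctured disc. She shows that module categories over the stack of local systems \emph{with restricted variation} embed fully faithfully into factorization $\Rep(\cG)$-module categories. A spectral decomposition thereby becomes a property of the Hecke structure. Restricting the variation removes a basic difficulty: the stack of all irregular local systems is not algebraic.

The same difficulty occurs on $U$. Already in rank one, the exponents contribute factors $\mathbb A^1/\mathbb Z$ and the irregular parts contribute factors $\mathbb A^n_{\dR}$. In this paper we treat the global problem, and we allow both to vary.

\subsection{Statement of the result}

Let $\bH$ be the Hecke category of $U$ and let
$$\Loc:\bH\to\QCoh(\LS_{\cG}(U))$$
be the tautological functor. An object of $\bH$ is \emph{bounded} if it involves a bounded number of modifications of bounded size; see \S\ref{ss:hecke}. For example, compact objects of the Ran category of $\Rep(\cG)$ give bounded objects.

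Let $N=\sum_{s\in S}n_s s$ with all $n_s\ge1$. A local system has \emph{depth $\le N$} if its slopes at each $s$ are at most $n_s-1$. Such local systems form a formal substack $\LS^{\le N}\subset\LS_{\cG}(U)$.

\begin{mainthm}\label{A}
Assume that $g+\deg N\ge3$. If $a\in\bH$ is bounded and $\Loc(a)$ vanishes on $\LS^{\le N}$, then $a$ acts by zero on $\D(\Bun_{G,N})$.
\end{mainthm}

Here $\Bun_{G,N}$ classifies $G$-bundles trivialized along $N$. The three excluded cases are covered after increasing $N$. One consequence is that the eigenvalue of every non-zero Hecke eigensheaf of level $N$ has depth $\le N$ (Corollary \ref{cor:depth}).

\subsubsection{}
Our main result upgrades vanishing to an action. Let $K\subset K'$ be level subgroups with commutative quotient $A$. By the Fourier--Mellin transform, $\D(\Bun_K)$ can be localized over subsets $\Omega$ of the space $\fa^*=\on{Lie}(A)^*$ of local parameters. We call $\Omega$ \emph{non-resonant} if no reducible Higgs field has its polar part in $\Omega$.

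\begin{mainthm}\label{B}
Let $\Omega$ be non-resonant, and assume that $\Bun_K$ is very good (for example, that $g\ge2$). Then the Hecke action on $\D(\Bun_K)^\Omega$ extends uniquely to an action of $\QCoh(\LS^{\le N})$. In particular $\QCoh(\LS_{\cG}(U))$ acts.
\end{mainthm}

Here $N$ is any divisor such that $K$ contains the congruence subgroup of level $N$. Theorem \ref{B} applies in the following situations (\S\ref{ss:nonres}):
\begin{itemize}
\item poles of any prescribed orders, where the irregular types run over all those with regular leading term and the exponents run over the complement of countably many hyperplanes;
\item an affine generic (simple supercuspidal) condition at one point, with \emph{arbitrary} level structure and no further condition at the others.
\end{itemize}
It also gives the spectral action for each fixed non-resonant parameter.

\subsubsection{}
The input on the spectral side is a counterpart on $U$ of the affine case of the theorem of \cite{Bo}, for families whose variation is not restricted.

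\begin{mainthm}\label{C}
Let $T$ be a separated scheme of finite type with a map $\sigma:T\to\LS^{\le N}$. Then
$$\QCoh(\LS^{\le N})\otimes_{\bH}\QCoh(T)\to\QCoh(T)$$
is an equivalence.
\end{mainthm}

\subsubsection{What is not proved}
At resonant parameters we obtain Theorem \ref{A}, but not an action of $\QCoh(\LS_{\cG}(U))$. In particular, Theorem \ref{B} does not contain the tame theorem of \cite{Fa}, which allows resonance. We also do not compare our action with local actions at the points of $S$.

\subsection{Motivation}

\subsubsection{}
In the Betti setting, a locally constant Hecke action is the same thing as an action of quasi-coherent sheaves on the character stack; see \cite{NY}. The de Rham statement has more content. For $\mathbb G_m$, the Hecke category is essentially the convolution category of divisors on $U$. The assertion is then that divisors act through a generalized Jacobian.

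\subsubsection{}
On a projective curve, $\Loc$ has a continuous fully faithful right adjoint, so vanishing implies the existence of the action. That argument uses the properness of $X$ and the algebraicity of $\LS_{\cG}(X)$. Both fail for $U$, and Theorem \ref{C} is our substitute.

\subsection{Outline of the argument}

Following Drinfeld and Gaitsgory, we produce families of Hecke eigensheaves by Kac--Moody localization at the critical level, with insertions at moving points. That such families suffice, without Eisenstein series, was observed in \cite{Fa}. We let the insertions run over all of $X$, including $S$. The resulting families are compact, and generate, on every quasi-compact open substack of $\Bun_K$. This gives Theorem \ref{A}.

For non-resonant $\Omega$, all objects of $\D(\Bun_K)^\Omega$ come from a single quasi-compact open substack. The category is therefore monadic over a product of categories $\QCoh(T)$. By Theorem \ref{C} the monad is linear over $\QCoh(\LS^{\le N})$, which gives Theorem \ref{B}.

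Theorem \ref{C} concerns flat isomorphisms between two families of local systems. These do not form an affine scheme, because de Rham cohomology in families is not perfect. We normalize the isomorphisms at a point $x\in U$. The cohomology of $U$ relative to $x$ has fibers concentrated in degree one and of bounded dimension, so its high symmetric powers vanish. It follows that normalized isomorphisms are governed by a single coalgebra, a direct summand of a finite Koszul complex. The use of such symmetric powers goes back to Deligne's proof of geometric class field theory and to \cite{FGV}.

\subsection{Notation and conventions}

DG categories are presentable, and $\Fun$ denotes continuous functors. A \emph{point} of a prestack is a point with values in a field extension of $k$. We write $T_G\subset G$ for a maximal torus.

For a prestack $\mathcal Y$ locally almost of finite type, we take $\QCoh(\mathcal Y)$ to be the limit over eventually coconnective affine schemes of finite type mapping to $\mathcal Y$. The usual limit over all affine schemes acts through this one. We use three standard facts from \cite{Ga2,GR}.
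\begin{itemize}
\item The functor $\Upsilon:\QCoh(\mathcal Y)\to\IndCoh(\mathcal Y)$, $a\mapsto a\otimes\omega_{\mathcal Y}$, is fully faithful.
\item An object of either category vanishes if its fibers (respectively $!$-fibers) at all points vanish.
\item If $f$ is ind-inf-schematic and ind-proper, then $f^!$ has a left adjoint $f_*$, which satisfies base change and the projection formula.
\end{itemize}

We fix a square root of $\Omega_X$. Using the Pfaffian line bundle, we identify D-modules on $\Bun_K$ with critically twisted ones, as in \cite{BD}.

\subsection{Organization of the paper}
Section \ref{s:prelim} recalls the Hecke category. Section \ref{s:statement} gives the precise statements. Section \ref{s:red} reduces them to Theorem \ref{C} and to the existence of enough eigen-families. Section \ref{s:proof} proves Theorem \ref{C}. The eigen-families are constructed in Appendix \ref{app:eigen}, using two facts about $\Bun_K$ collected in Appendix \ref{app:bun}.

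\section{Preliminaries on Hecke actions}\label{s:prelim}

\subsection{The Hecke category}\label{ss:hecke}

\subsubsection{}
Let $\bD$ be a symmetric monoidal DG category. A \emph{local system with coefficients in $\bD$} is a symmetric monoidal functor
$$\tau:\Rep(\cG)\to\bD\otimes\D(U),\qquad V\mapsto V_\tau .$$
We denote by $\Gamma(U,-)$ the functor of sections of the underlying $\cO$-module. We denote by $C_{\dR}(U,-)$ the de Rham complex, placed in degrees $0$ and $1$. The latter is right adjoint to $\bD\to\bD\otimes\D(U)$.

\subsubsection{}\label{sss:H}
We recall the following from \cite[\S8.2]{AGKRRV}.
\begin{itemize}
\item There is a universal local system $u$. Its category of coefficients is denoted $\bH$.
\item The category $\bH$ is generated under colimits by shifts of the objects
\begin{equation}\label{gens}
\Gamma(U,V_{1,u})\otimes\dots\otimes\Gamma(U,V_{m,u}).
\end{equation}
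\item An action of $\bH$ on $\bC$ is a compatible system, over finite sets $I$, of $\D(U^I)$-linear actions of $\Rep(\cG)^{\otimes I}$ on $\bC\otimes\D(U^I)$. Linear functors are described in the same way.
\end{itemize}
In particular, the Hecke functors $H_V$ define an action $a,c\mapsto a\star c$ of $\bH$ on D-modules on $\Bun_G$ with any level structure along $S$.

\begin{df}
Let $\bH_{\le d}$ be the cocomplete stable subcategory generated by the objects \eqref{gens} with $m\le d$ and $\dim V_i\le d$. An object of $\bH$ is \emph{bounded} if it lies in some $\bH_{\le d}$.
\end{df}

\subsection{Spectral modules}

Let $\bH\to\bQ$ be a symmetric monoidal functor.

\begin{df}
An $\bH$-module $\bC$ is \emph{spectral} (over $\bQ$) if evaluation at the unit $\Fun_{\bH}(\bQ,\bC)\to\bC$ is an equivalence.
\end{df}

\begin{lm}\label{lm:spectral}
\begin{enumerate}
\item If $\bC$ is spectral, the space of extensions of the $\bH$-action to a $\bQ$-action is contractible.
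\item Spectral modules are stable under limits and under tensoring with dualizable DG categories.
\item Let $F:\bC\rightleftarrows\bC':F^R$ be an adjunction of continuous $\bH$-linear functors, with $F^R$ conservative. If $\bC$ is spectral, so is $\bC'$.
\end{enumerate}
\end{lm}

\begin{proof}
The functor $\Fun_{\bH}(\bQ,-)$ is right adjoint to restriction of scalars. So $\Fun_{\bH}(\bQ,\bC)$ is final among $\bQ$-modules with an $\bH$-linear functor to $\bC$, and this gives (1). Part (2) holds because $\Fun_{\bH}(\bQ,-)$ commutes with both operations.

For (3), apply $\Fun_{\bH}(\bQ,-)$ to the adjunction. The new right adjoint is again continuous and conservative, so both adjunctions are monadic. Evaluation commutes with both adjoints. It therefore identifies the two monads, and hence their categories of modules.
\end{proof}

\section{Statement of the result}\label{s:statement}

\subsection{Local systems of bounded depth}

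\subsubsection{}
Put $\LS_{\cG}(U)=\on{Maps}(U_{\dR},B\cG)$. A point $\tau$ has depth $\le N$ if for every $V$ the slopes of $V_\tau$ at each $s\in S$ are at most $n_s-1$. Equivalently, after a finite field extension, $V_\tau$ extends to a vector bundle on $X$ on which the connection has poles bounded by $N$.

Let $\LS^{\le N}$ be the subprestack of those families all of whose points have depth $\le N$. From now on $\bQ=\QCoh(\LS^{\le N})$, and ``spectral'' refers to $\Loc:\bH\to\bQ$.

\begin{lm}\label{lm:specialization}
The condition of depth $\le N$ is stable under specialization.
\end{lm}

\begin{proof}
Let $R$ be a discrete valuation ring and $\tau$ a local system on $U_R$ whose generic fiber has depth $\le N$. Glue $V_\tau$ with an extension of its generic fiber as above. We get a vector bundle on the regular surface $X_R$ minus finitely many closed points. It extends to $X_R$, and by normality the connection still has poles bounded by $N$.
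\end{proof}

\subsubsection{}
We will use the index formula \cite[II.6.21]{De}. For a connection $\cE$ of rank $r$ on $U$ over a field, $C_{\dR}(U,\cE)$ is finite-dimensional, with Euler characteristic
\begin{equation}\label{index}
r(2-2g-|S|)-\sum_{s\in S}\on{Irr}_s(\cE).
\end{equation}

\subsection{Level structures}

Let $K_N\subset\prod_{s\in S}G(\cO_s)$ be the congruence subgroup of level $N$. Fix a subgroup $K$ with $K_N\subset K\subset\prod_sG(\cO_s)$ and $K/K_N$ unipotent. Let $\Bun_K$ be the stack of $G$-bundles with $K$-level structure.

As in \cite[\S1.1]{BD}, $\Bun_K$ is \emph{very good} if, for each $n>0$, the points with an $n$-dimensional automorphism group have codimension $>n$. By Lemma \ref{lm:good}, this holds if $g\ge2$. It also holds if $K\subset K_{N_0}$ for an effective divisor $N_0\ne0$ with $g+\deg N_0\ge3$.

\subsection{Non-resonant parameters}\label{ss:nonres}

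\subsubsection{}
Suppose that $K$ is normal in $K'\subset\prod_sG(\cO_s)$ and that $A=K'/K$ is connected and commutative. Then $A$ acts on $\Bun_K$, and the convolution action of $\D(A)$ commutes with $\bH$.

The algebra $\Sym(\fa)=\cO(\fa^*)$ of invariant differential operators acts on sections of D-modules on $A$. Let $\Omega\subset\fa^*$ be the complement of a family of hypersurfaces, stable under translation by the characters $X^*(A)$. The Fourier--Mellin transform takes convolution to tensor product over $\cO(\fa^*)$. So inverting the equations of these hypersurfaces gives an idempotent algebra $e_\Omega\in\D(A)$. Put
$$\D(\Bun_K)^\Omega=e_\Omega\star\D(\Bun_K).$$
This full subcategory is stable under colimits and under $\bH$. Its inclusion has the $\bH$-linear left adjoint $e_\Omega\star-$.

\subsubsection{}
A cotangent vector to $\Bun_K$ at $\cP$ is a Higgs field $\phi\in\Gamma(U,\fg^*_\cP\otimes\Omega_X)$ that annihilates $\on{Lie}(K)$ under the residue pairing. Its pairing with $\on{Lie}(K')$ is an element $\mu(\phi)\in\fa^*$.

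\begin{df}
The set $\Omega$ is \emph{non-resonant} if, over any algebraically closed field, no Higgs field with $\mu(\phi)\in\Omega$ preserves a reduction to a proper parabolic subgroup.
\end{df}

\begin{ex}[Poles of arbitrary order]
Let $K_s$ be generated by the congruence subgroup of level $n_s$ in $T_G$, the positive root subgroups of level $\lfloor n_s/2\rfloor$, and the negative root subgroups of level $\lceil n_s/2\rceil$. Let $K'_s=T_G(\cO_s)K_s$. For $n_s=1$ this is an Iwahori subgroup. An element of $\fa^*$ is a collection of polar parts
$$\xi_s=\sum_{i=1}^{n_s}\xi_{s,i}\,t^{-i}dt,\qquad \xi_{s,i}\in\on{Lie}(T_G)^*.$$
Let $\Omega$ be defined by two conditions. First, $\xi_{s,n_s}$ is regular whenever $n_s\ge2$. Second,
$$\sum_s\langle\xi_{s,1},w_s\varpi\rangle\notin\mathbb Q$$
for every fundamental coweight $\varpi$ and all Weyl group elements $w_s$.

This set is non-resonant. Suppose $\mu(\phi)=\xi\in\Omega$. If $n_s\ge2$, then $\phi$ is formally conjugate at $s$ to a diagonal form with polar part $\xi_s$. If $n_s=1$, the semisimple part of its residue is conjugate to $\xi_{s,1}$. A $\phi$-stable reduction to the maximal parabolic attached to $\varpi$ would thus give a $1$-form on $U$ with residues $\langle\xi_{s,1},w_s\varpi\rangle$. This contradicts the residue theorem.
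\end{ex}

\begin{ex}[One supercuspidal place]
Let $G$ be simple. At one point of $S$, let $K'_s\supset K_s$ be the first two pro-unipotent terms of the Moy--Prasad filtration of an Iwahori subgroup. At the other points let $K'_s=K_s$ be arbitrary. Then $\fa^*$ has coordinates indexed by the affine simple roots. Let $\Omega$ be the locus where none of them vanishes.

If $\mu(\phi)\in\Omega$, then $\phi$ is regular semisimple at $s$, with anisotropic centralizer. So it lies in no proper parabolic subalgebra, and $\Omega$ is non-resonant.
\end{ex}

\subsection{Main result}

The following statement contains Theorems \ref{A} and \ref{B}.

\begin{thm}\label{main}
Assume that $\Bun_K$ is very good.
\begin{enumerate}
\item If $a\in\bH$ is bounded and $\Loc(a)=0$ in $\bQ$, then $a$ acts by zero on $\D(\Bun_K)$.
\item If $\Omega$ is non-resonant, then $\D(\Bun_K)^\Omega$ is spectral.
\end{enumerate}
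\end{thm}

\begin{cor}
Let $\Omega$ be non-resonant and let $\chi$ be a character D-module on $A$ with parameter in $\Omega(k)$. Then the category of $(K',\chi)$-equivariant automorphic D-modules is spectral.
\end{cor}

\begin{proof}
Since $e_\Omega\star\chi=\chi$, this category is the totalization of the cosimplicial $\bH$-module $\D(\Bun_K)^\Omega\otimes\D(A)^{\otimes\bullet}$. Apply Lemma \ref{lm:spectral}(2).
\end{proof}

\begin{cor}\label{cor:depth}
The eigenvalue $\tau$ of a non-zero Hecke eigensheaf in $\D(\Bun_K)$ has depth $\le N$.
\end{cor}

\begin{proof}
Suppose that some slope of $V_\tau$ at some $s$ exceeds $n_s-1$. Choose $m>\dim V$ and $x\in U$. By Riemann--Roch, there is a connection $\cE$ on the trivial bundle of rank $m$ over $U\setminus x$ whose slopes at each $s\in S$ all equal $n_s-1+1/m$. Consider the bounded object
$$b=C_{\dR}(U\setminus x,\cE\otimes V_u).$$

The slopes of a connection of rank $\dim V$ have denominators less than $m$. So at any point $\tau'$, each slope of $\cE\otimes V_{\tau'}$ at $s$ is the maximum of $n_s-1+1/m$ and a slope of $V_{\tau'}$. In particular these slopes are positive, and the fiber of $b$ at $\tau'$ is concentrated in degree $1$. By \eqref{index}, its dimension is a constant $h$ on $\LS^{\le N}$, and is larger than $h$ at $\tau$.

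Thus $\Sym^{h+1}b$ vanishes on $\LS^{\le N}$ but acts non-trivially on the eigensheaf. This contradicts Theorem \ref{main}(1).
\end{proof}

\section{Reductions}\label{s:red}

Write $\bC=\D(\Bun_K)$. The letter $\cU$ will denote the preimage in $\Bun_K$ of a quasi-compact open substack of $\Bun_G$, and $j$ its embedding. We regard $\D(\cU)$ as a full subcategory of $\bC$ via $j_*$. It is stable under colimits.

\subsection{Families of eigensheaves}

\begin{lm}\label{lm:local}
Given $d$ and $\cU$, there is $\cU'\supset\cU$ such that for all $a\in\bH_{\le d}$:
\begin{enumerate}
\item $a\star\D(\cU)\subset\D(\cU')$;
\item if $c|_{\cU'}=0$, then $(a\star c)|_{\cU}=0$.
\end{enumerate}
\end{lm}

\begin{proof}
Both conditions are stable under colimits in $a$. For the objects \eqref{gens}, the relevant Hecke correspondence is of finite type over $\Bun_G$ on both sides. Take $\cU'$ to contain all bundles that it relates to bundles in $\cU$.
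\end{proof}

The next statement is proved in Appendix \ref{app:eigen}.

\begin{pr}\label{pr:eigen}
There are separated schemes $T_i$ of finite type, maps $\sigma_i:T_i\to\LS^{\le N}$ and continuous $\bH$-linear functors $F_i:\QCoh(T_i)\to\bC$ with the following property. For every $\cU$, the right adjoints $F_i^R$ are continuous and jointly conservative on $\D(\cU)$.
\end{pr}

We do not claim that $F_i^R$ is continuous on all of $\bC$.

\begin{lm}\label{lm:linear}
For $a\in\bH$ bounded and $c\in\D(\cU)$, the natural map
$$\sigma_i^*\Loc(a)\otimes F_i^R(c)\to F_i^R(a\star c)$$
is an isomorphism.
\end{lm}

\begin{proof}
By Lemma \ref{lm:local}(1) and Proposition \ref{pr:eigen}, both sides commute with colimits in $a\in\bH_{\le d}$. By induction on the number of factors in \eqref{gens}, we may assume that $a=\Gamma(U,V_u)$.

The functor $F_i\otimes\on{id}_{\QCoh(U)}$ commutes with the action of the dualizable object $V_u\in\bH\otimes\QCoh(U)$ and of its dual. Hence so does its right adjoint. This right adjoint is given by $F_i^R$ on underlying objects of $\cO(U)$-modules. Apply this to $c\otimes\cO(U)$, and note that $F_i^R(c\otimes\cO(U))=F_i^R(c)\otimes\cO(U)$ by continuity on $\D(\cU)$.
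\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}

Let $a$ be bounded with $\Loc(a)=0$. If $c\in\D(\cU)$, then $a\star c\in\D(\cU')$. By Lemma \ref{lm:linear}, $a\star c$ is killed by every $F_i^R$. Hence $a\star c=0$.

Now let $c$ be arbitrary. By Lemma \ref{lm:local}(2), the restriction of $a\star c$ to $\cU$ is unchanged if we replace $c$ by $j'_*j'^*c\in\D(\cU')$. So this restriction vanishes for every $\cU$. \qed

\subsection{Reduction of Theorem \ref{main}(2) to Theorem \ref{C}}

\begin{lm}\label{lm:support}
If $\Omega$ is non-resonant, then $\bC^\Omega\subset\D(\cU)$ for some $\cU$.
\end{lm}

\begin{proof}
Choose $\cU$ so large that every $\cP\notin\cU$ has a reduction to a maximal parabolic $P$ with
$$H^0(X,(\fg/\mathfrak p)_\cP\otimes\Omega_X(N))=0 .$$
This is possible because outside a quasi-compact open substack some gap in the Harder--Narasimhan type is large. For such $\cP$, every Higgs field in $T^*_\cP\Bun_K$ preserves the reduction. So $\mu(T^*_\cP\Bun_K)$ does not meet $\Omega$.

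Let $A_0\subset A$ be the identity component of the image of $\on{Aut}_{\Bun_{K'}}(\cP)$. The exact sequence
$$\on{Lie}\on{Aut}_{\Bun_{K'}}(\cP)\to\fa\to H^0(T_\cP\Bun_K)$$
shows that $\mu(T^*_\cP\Bun_K)=\fa_0^\perp$.

Let $c\in\bC^\Omega$, and let $c_\cP$ be its $!$-pullback along the orbit map $A\to\Bun_K$ of $\cP$. It is equivariant for a connected group acting through $A_0$. So its cohomology is set-theoretically supported, over $\cO(\fa^*)$, on $\fa_0^\perp+X^*(A)$. This set misses $\Omega$, whence $e_\Omega\star c_\cP=0$. But $e_\Omega\star c_\cP=c_\cP$. Thus all $!$-fibers of $c$ outside $\cU$ vanish, and $c=j_*j^*c$.
\end{proof}

\subsubsection{}
Consider the adjunction
$$\bigoplus_i\,(e_\Omega\star-)\circ F_i:\ \prod_i\QCoh(T_i)\ \rightleftarrows\ \bC^\Omega\ :(F_i^R)_i .$$
By Lemma \ref{lm:support} and Proposition \ref{pr:eigen}, the right adjoint is continuous and conservative. By Lemma \ref{lm:linear} it commutes with bounded objects of $\bH$. These generate $\bH$, so it is $\bH$-linear.

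By Theorem \ref{C},
$$\Fun_{\bH}(\bQ,\QCoh(T_i))\simeq\Fun_{\QCoh(T_i)}\bigl(\bQ\otimes_{\bH}\QCoh(T_i),\QCoh(T_i)\bigr)\simeq\QCoh(T_i).$$
So each $\QCoh(T_i)$ is spectral. By Lemma \ref{lm:spectral}(2) and (3), so is $\bC^\Omega$. \qed

\section{Proof of the main theorem}\label{s:proof}

It remains to prove Theorem \ref{C}. Fix a point $x\in U(k)$ and an embedding $\cG\subset SL_n$. We view $\cG$ as a closed subvariety of the space $M$ of $n\times n$ matrices, with its action of $\cG\times\cG$.

\subsection{Flat sections}

\subsubsection{}
Let $\bX$ be a symmetric monoidal DG category. Let $\tau,\sigma$ be two local systems with coefficients in $\bX$, with an identification $\sigma_x\simeq\tau_x$ of their fibers. A finite-dimensional representation $W$ of $\cG\times\cG$ gives an object $W_{\tau,\sigma}\in\bX\otimes\D(U)$. Put
$$E(W)=\on{fib}\bigl(C_{\dR}(U,W_{\tau,\sigma})\to(W_{\tau,\sigma})_x\bigr)\in\bX .$$
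These objects need not be dualizable. For this reason we represent flat sections by algebras in the opposite category.

\subsubsection{}
Put $\bX^\circ=\on{Ind}(\bX^{\on{op}})$, formed in a larger universe. Write $a^\circ$ for an object $a\in\bX$ viewed in $\bX^\circ$. The objects $a^\circ$ are exactly the compact ones.

Let $\on{Aff}(\bX)$ be the category opposite to that of commutative algebras in $\bX^\circ$. By an \emph{$\bX$-point} of one of its objects we mean a map from $\Spec\mathbf 1$. For example, the $\bX$-points of $\mathbb V(a):=\Spec\Sym(a^\circ)$ are the maps $\mathbf 1\to a$ in $\bX$.

Since we have passed to opposite categories, $C_{\dR}(U,-)$ induces a \emph{left} adjoint to $\bX^\circ\to(\bX\otimes\D(U))^\circ$. So the latter functor preserves limits, and the functor it induces on commutative algebras has a left adjoint. We obtain a limit-preserving Weil restriction functor
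$$\Sect:\on{Aff}(\bX\otimes\D(U))\to\on{Aff}(\bX),\qquad \Sect(\mathbb V(a))=\mathbb V(C_{\dR}(U,a)).$$

\subsubsection{}\label{sss:sect}
The assignment $W^*\mapsto(W_{\tau,\sigma})^\circ$ extends to a continuous symmetric monoidal functor on $\Rep(\cG\times\cG)$. It takes an affine derived $\cG\times\cG$-scheme $Y$ to an object $Y_{\tau,\sigma}\in\on{Aff}(\bX\otimes\D(U))$.

Suppose that $Y$ has a base point fixed by the diagonal copy of $\cG$. The identification $\sigma_x\simeq\tau_x$ then gives an $\bX$-point of $(Y_{\tau,\sigma})_x$. Let $\Sect_x(Y)$ be the fiber of
$$\Sect(Y_{\tau,\sigma})\to(Y_{\tau,\sigma})_x$$
over it. We give $\cG$ and $M$ the base point $1$. Any other representation $W$ gets the base point $0$, so that $\Sect_x(W)=\mathbb V(E(W))$.

We record two properties.
\begin{enumerate}
\item The formation of $\Sect_x(Y)$ commutes with continuous symmetric monoidal functors $\bX\to\bD$. Indeed, $\cO(Y)$ is a colimit of free algebras, and $C_{\dR}(U,-)$ commutes with such functors.
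\item The $\bD$-points of $\Sect_x(\cG)$ are the isomorphisms $\sigma_\bD\simeq\tau_\bD$ that extend the given one at $x$. Indeed, the tensor product functor $\Rep(\cG\times\cG)\to\Rep(\cG)$ identifies its target with modules over $\cO(\cG)$.
\end{enumerate}

\begin{pr}\label{pr:finite}
Suppose that for each finite-dimensional $W$ we have $\Sym^dE(W)=0$ for $d\gg0$. Then $\Sect_x(\cG)=\Spec\cK^\circ$ for an object $\cK\in\bX$.
\end{pr}

\begin{proof}
We must show that the algebra of functions on $\Sect_x(\cG)$ is a compact object of $\bX^\circ$. The algebra of functions on $\Sect_x(M)$ is
$$\Sym\bigl(C_{\dR}(U,M_{\tau,\sigma})^\circ\bigr)\otimes_{\Sym((M_{\tau,\sigma})_x^\circ)}\mathbf 1 .$$
It has an exhaustive increasing filtration with graded pieces $(\Sym^dE(M))^\circ$, $d\ge0$. So it is compact. We will show that $\Sect_x(\cG)$ is a retract of $\Sect_x(M)$.

Choose an equivariant map $f:M\to W$ whose coordinates generate the ideal of $\cG$. Choose $m\ge1$ with $\Sym^mE(W)=0$. Let $\pi:W\to\Sym^mW$ be the $m$-th power map. Let $Y_1$ and $Y_m$ be the derived zero loci of $f$ and of $\pi\circ f$. We have equivariant maps
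$$\cG\to Y_1\to Y_m .$$
Their composite is a finite succession of equivariant square-zero extensions. The obstructions to extending the identity of $\cG$ over these lie in positive equivariant Ext groups out of $\Omega^1_{\cG}$. They vanish, because $\cG$ is smooth and affine and $\cG\times\cG$ is reductive. So there is an equivariant retraction $Y_m\to\cG$, and the identity of $\Sect_x(\cG)$ factors as
\begin{equation}\label{retract}
\Sect_x(\cG)\to\Sect_x(Y_1)\to\Sect_x(Y_m)\to\Sect_x(\cG).
\end{equation}

The two middle terms are the fibers over $0$ of $f_*$ and of $\pi_*\circ f_*$, where
$$\Sect_x(M)\xrightarrow{f_*}\mathbb V(E(W))\xrightarrow{\pi_*}\mathbb V(E(\Sym^mW)).$$
Our constructions apply equally to graded algebras, so $\pi_*$ is homogeneous of degree $m$. It is therefore given by a morphism $\Sym^mE(W)\to E(\Sym^mW)$. The source of this morphism is zero, so $\pi_*$ is null as a pointed map.

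A pointed null-homotopy of $\pi_*$ identifies $\Sect_x(Y_m)$ with the product of $\Sect_x(M)$ and the loop object of $\mathbb V(E(\Sym^mW))$. Under this identification, the middle arrow of \eqref{retract} has trivial second component. So it factors through $\Sect_x(M)$.
\end{proof}

\subsection{The graph of a family}

\subsubsection{}
Now let $\sigma:T\to\LS^{\le N}$ be as in Theorem \ref{C}. Using fibers at $x$, form
$$Z=\LS^{\le N}\times_{B\cG}T,\qquad \bX=\QCoh(Z).$$
Since $Z\to\LS^{\le N}\times T$ is a base change of the affine diagonal of $B\cG$, we have
$$\bX\simeq\bQ\otimes_{\Rep(\cG)}\QCoh(T).$$
Let $\tau$ and $\sigma$ be the local systems with coefficients in $\bX$ coming from the two factors. Let $\gamma:T\to Z$ be the graph of $\sigma$. It is a section of the projection $Z\to T$.

\begin{lm}
The hypothesis of Proposition \ref{pr:finite} holds for $\bX$.
\end{lm}

\begin{proof}
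A flat section that vanishes at $x$ is zero. So the fiber of $E(W)$ at any point of $Z$ is concentrated in degree $1$. The connection $W_{\tau,\sigma}$ has slopes at most $n_s-1$ at $s$. By \eqref{index}, the fiber has dimension at most
$$h=(2g-1+\deg N)\dim W .$$
For $d>h$, all fibers of $\Sym^dE(W)$ therefore vanish.
\end{proof}

\begin{lm}
The map $\gamma$ is ind-inf-schematic and ind-proper.
\end{lm}

\begin{proof}
Let $S'\to Z$ be a map from an affine scheme of finite type. Then $S'\times_ZT$ classifies flat sections of the smooth affine scheme $\cG_{\tau,\sigma}$ over $U\times S'$ that equal $1$ at $x$. It is locally almost of finite type and admits deformation theory. Its classical truncation is closed in the ind-affine ind-scheme of sections of the vector bundle $M_{\tau,\sigma}$. It remains to check the valuative criterion for its closed subschemes of finite type.

Let $R$ be a discrete valuation ring over $S'$ with uniformizer $p$, and let $\psi$ be such a section over $R[1/p]$. Let $e\ge0$ be minimal such that $p^e\psi$ is a regular section of $M_{\tau,\sigma}$ on $U_R$. If $e>0$, the reduction of $p^e\psi$ modulo $p$ is a non-zero flat section vanishing at $x$, which is impossible. So $\psi$ is regular. It lies in any closed subscheme that contains its generic point.
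\end{proof}

\subsubsection{}
Let $\cK\in\bX$ be given by Proposition \ref{pr:finite}. The tautological isomorphism $\gamma^*\sigma\simeq\gamma^*\tau$ is a $\QCoh(T)$-point of $\Sect_x(\cG)$. It gives a map $\epsilon:\cO_T\to\gamma^*\cK$.

\begin{pr}\label{pr:adjoint}
For $a,a'\in\bX$, pullback followed by composition with $\epsilon$ gives an isomorphism
$$\Hom_\bX(\cK\otimes a,a')\simeq\Hom_{\QCoh(T)}(\gamma^*a,\gamma^*a').$$
\end{pr}

\begin{proof}
By adjunction, $\epsilon$ defines a map $\gamma_*\omega_T\to\Upsilon(\cK)$ in $\IndCoh(Z)$. We claim that it is an isomorphism. It suffices to check this on the $!$-fiber at each point $z$. After extending scalars, we may assume that $z$ is rational.

Let $P=z\times_ZT$ be the space of normalized flat isomorphisms $\sigma_z\simeq\tau_z$. At $z$, the complexes $C_{\dR}(U,W_{\tau,\sigma})$ are finite-dimensional. Write $\cO(\cG)$ as a colimit of free algebras. This shows that $P$ is an affine derived scheme, and that $\cK_z^\circ$ is the image of $\cO(P)$ under the fully faithful continuous functor
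$$\Vect\to\Vect^\circ,\qquad V\mapsto(V^*)^\circ\quad(\dim V<\infty).$$
Since $\cK_z^\circ$ is compact, $\cO(P)$ is finite-dimensional and $\cK_z=\cO(P)^*$.

By base change, the $!$-fiber of $\gamma_*\omega_T$ at $z$ is $\Gamma^{\IndCoh}(P,\omega_P)=\cO(P)^*$. Our map is induced by the universal isomorphism over $P$, so it is the identity. This proves the claim.

Now use the full faithfulness of $\Upsilon$ and the projection formula:
\begin{align*}
\Hom(\cK\otimes a,a')&\simeq\Hom(a\otimes\gamma_*\omega_T,\Upsilon a')\\
&\simeq\Hom(\Upsilon\gamma^*a,\Upsilon\gamma^*a')\simeq\Hom(\gamma^*a,\gamma^*a').\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem \ref{C}}

The tautological point of $\Sect_x(\cG)$ defines a symmetric monoidal functor
\begin{equation}\label{kleisli}
\cK^\circ\text{-mod}(\bX^\circ)\to\QCoh(T)^\circ .
\end{equation}
Its source is compactly generated by the free modules $\cK^\circ\otimes a^\circ$, which it sends to $(\gamma^*a)^\circ$. By Proposition \ref{pr:adjoint}, it is fully faithful on these. Pullback along $Z\to T$ is a section of $\gamma^*$, so every compact object of the target is of the form $(\gamma^*a)^\circ$. Hence \eqref{kleisli} is an equivalence.

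Let $\bX\to\bD$ be a continuous symmetric monoidal functor. We identify the following three spaces.
\begin{enumerate}
\item Continuous symmetric monoidal functors $\QCoh(T)\to\bD$ under $\bX$.
\item Continuous symmetric monoidal functors $\QCoh(T)^\circ\to\bD^\circ$ under $\bX^\circ$.
\item Isomorphisms $\sigma_\bD\simeq\tau_\bD$ extending the given one at $x$.
\end{enumerate}
A functor as in (2) sends $\QCoh(T)^{\on{op}}$ into $\bD^{\on{op}}$, because $\gamma^*$ is essentially surjective. The resulting functor $\QCoh(T)\to\bD$ is continuous, since it is the composite $\QCoh(T)\to\bX\to\bD$. So (1) and (2) agree.

By \eqref{kleisli} and the universal property of a category of modules, (2) is the space of algebra maps from the image of $\cK^\circ$ in $\bD^\circ$ to the unit. By \S\ref{sss:sect}, this is (3).

Finally, by the universal property of $\bH$, (3) is the space of continuous symmetric monoidal functors $\bQ\otimes_{\bH}\QCoh(T)\to\bD$ under $\bX$. The identification of (1) with (3) is given by pulling back the tautological isomorphism on $T$. So it is induced by the functor in Theorem \ref{C}, which is an equivalence by Yoneda's lemma. \qed

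\appendix

\section{Eigen-families with moving insertions}\label{app:eigen}

We prove Proposition \ref{pr:eigen}. The construction follows \cite{BD} and \cite{Ga1}; see \cite{GLC} for the unramified theory. The point that needs care is that the insertions may collide with each other and with $S$.

\subsection{Input from Kac--Moody theory}

\subsubsection{}\label{sss:BD}
Let $\mathbf V$ be the vacuum module at the critical level, and let $\mathfrak z=\on{End}(\mathbf V)$. We use the following results.
\begin{enumerate}
\item (Feigin--Frenkel, Beilinson--Drinfeld.) The scheme $\Spec\mathfrak z$ is the scheme of $\cG$-opers on the disc. For the Satake sheaf $\mathcal S_V$ there is an isomorphism
$$\mathcal S_V\star\mathbf V\simeq\mathbf V\otimes_{\mathfrak z}V_{\on{Op}},$$
where $V_{\on{Op}}$ is the fiber of the universal oper at the center of the disc. These isomorphisms are equivariant for all automorphisms of the formal disc and are compatible with tensor products. See \cite[\S5]{BD} and \cite[Theorem 1.2]{Ra}.
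\item Localization at a point where there is no level structure intertwines convolution with the Hecke functors \cite[\S7.14]{BD}.
\item Suppose that the level subgroup contains the congruence subgroup of a divisor $N'$. Localizing $\mathbf V$ at a moving point of $X\setminus N'$ defines an oper with coefficients in a commutative algebra of global twisted differential operators. This oper has singularities bounded by $N'$. See \cite[\S3.8]{BD} and \cite[Lemma 3]{Zhu}.
\end{enumerate}
Here a singularity of order $\le n$ means that the oper has the local form $d+t^{-n}(p_{-1}+\check{\mathfrak b}[[t]])dt$, with $p_{-1}$ a principal nilpotent. Its slopes are then at most $n-1$.

\subsection{The family away from the insertions}

\subsubsection{}
Fix representations $W_1,\dots,W_r$ of $G$, and put $B=X^r$. Let $\Delta\subset X\times B$ be the sum of the graphs of the $r$ projections. Let $\cE$ be the vector bundle on $\Bun_K\times B$ whose fiber at $(\cP,b)$ is $\bigotimes_i(W_{i,\cP})_{b_i}$. Let
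$$\cM=\on{ind}(\cE)\in\bC\otimes\QCoh(B)$$
be the induced twisted D-module. By Lemma \ref{lm:good}, it lies in degree $0$, is flat over $B$, and is torsion-free over $\cO_{\Bun_K}$.

\subsubsection{}
For $(y,b)\in(U\times B)\setminus\Delta$, the bundle $\cE_b$ depends only on $\cP|_{X\setminus y}$. Its pullback to the moduli of bundles with full level structure at $y$ is therefore equivariant for the loop group at $y$. So localization at $y$ with coefficients in $\cE$ is defined and commutes with that group. It sends $\mathbf V$ to $\cM$.

Apply this functor to \S\ref{sss:BD}(1), with $y$ and $b$ varying. We get an oper $\sigma$ on $(U\times B)\setminus\Delta$, with coefficients in a commutative $\cO_B$-algebra of endomorphisms of $\cM$. We also get isomorphisms
\begin{equation}\label{eigen}
H_V(\cM)\simeq\cM\otimes V_\sigma\qquad\text{over }(U\times B)\setminus\Delta ,
\end{equation}
where the tensor product is taken over that algebra. They are horizontal along $U$ and compatible with tensor products. Localizing at two distinct points at once shows that they are linear over the algebra, and that the isomorphisms at distinct points commute.

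\subsubsection{}
Suppose that the coordinates of $b$ are distinct and lie in $U$. Add first-order level structure at the $b_i$. Then $\cM_b$ is a direct summand of the direct image of the sheaf of twisted differential operators, because $W_i$ is a direct summand of $\cO(G)$. By \S\ref{sss:BD}(3), the oper $\sigma_b$ has singularities bounded by $N+\Delta_b$. Since $\cM$ is flat over $B$, the bound $N+\Delta$ holds over all of $B$.

Thus $\cM$ is a module over functions on the $B$-scheme of opers on $X$ with singularities bounded by $N+\Delta$. This scheme is affine and of finite type over $B$. Let $T$ be the closed subscheme defined by the annihilator of $\cM$. Then $\cO_T$ acts faithfully on $\cM$, so it is torsion-free over $B$.

\subsection{Extension across the insertions}

\subsubsection{}
Call a sheaf \emph{admissible} if it has a connection along $U$ and is of one of the following two kinds:
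\begin{itemize}
\item a coherent sheaf on $U\times T$;
\item a sheaf on $\Bun_K\times U\times B$ that is locally finitely generated over $\mathcal D_{\Bun_K}\otimes\cO_{U\times B}$.
\end{itemize}

\begin{lm}\label{lm:admissible}
An admissible sheaf that vanishes off $\Delta$ is zero. Consequently, admissible sheaves have no $\Delta$-torsion, and a horizontal map between two of them, defined off $\Delta$, extends uniquely.
\end{lm}

\begin{proof}
Work locally on $\Bun_K$. The annihilator of the sheaf in $\cO_{U\times B}$ (or in $\cO_{U\times T}$) is stable under differentiation along $U$. So its zero locus is a union of fibers of the projection along $U$. This locus is also contained in $\Delta$, so it is empty.

For the remaining statements, apply this to the $\Delta$-torsion subsheaf, and to the image of the map in the sheaf of polar parts along $\Delta$ of its target.
\end{proof}

\begin{pr}
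The oper $\sigma$ extends to a map $T\to\LS^{\le N}$, and \eqref{eigen} extends over $U\times B$.
\end{pr}

\begin{proof}
The functor $H_V$ is $\QCoh(U\times B)$-linear, with continuous right adjoint $H_{V^*}$. By the argument of Lemma \ref{lm:local}, it preserves objects that are compact on each $\cU$. So the cohomology sheaves of $H_V(\cM)$ are admissible. By Lemma \ref{lm:admissible} and \eqref{eigen}, $H_V(\cM)$ lies in degree $0$ and embeds into $\cM\otimes_TV_0(*\Delta)$. Here $V_0$ is the vector bundle underlying the oper, which is pulled back from $X$.

Fix $\cU$ meeting every component of $\Bun_K$. Since $\cM$ is torsion-free, $\cO_T$ acts faithfully on $\cM|_\cU$. Define a subsheaf on $U\times T$ by
$$\overline V=\{v\in V_0(*\Delta)\ :\ \cM\otimes v\subset H_V(\cM)\text{ over }\cU\}.$$
It is quasi-coherent, since $\cM|_\cU$ is finitely generated. It is stable under the connection, and it equals $V_\sigma$ off $\Delta$.

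We claim that $\overline V$ is coherent. Over $\cU$ we have $H_V(\cM)\subset\cM\otimes_TV_0(m\Delta)$ for some $m$. The quotient $V_0(*\Delta)/V_0(m\Delta)$ is flat over $T$. Locally on $B$, the sheaf $\cO_T$ embeds into a finite direct sum of copies of the module of sections of $\cM$ on an affine chart of $\cU$. So a section $v$ of this quotient with $\cM\otimes v=0$ is zero. Hence $\overline V\subset V_0(m\Delta)$, which proves the claim.

The Fitting ideals of $\overline V$ are horizontal. Off $\Delta$, each is either zero or the unit ideal. By Lemma \ref{lm:admissible}, the same is true everywhere, so $\overline V$ is locally free. By the same lemma, $V\mapsto\overline V$ is a symmetric monoidal functor and \eqref{eigen} extends. We obtain a map $T\to\LS_{\cG}(U)$.

Every generic point of $T$ lies over the generic point of $B$, where $\Delta$ is disjoint from $S$. So these points have depth $\le N$. By Lemma \ref{lm:specialization}, all points of $T$ do.
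\end{proof}

\subsection{Proof of Proposition \ref{pr:eigen}}

View $\cM$ as an object of $\bC\otimes\QCoh(T)$. Let $F:\QCoh(T)\to\bC$ be the corresponding functor.

Iterating \eqref{eigen} identifies $H_{V_1}\cdots H_{V_m}(\cM)$ with $\cM\otimes_T(V_{1,\sigma}\boxtimes\dots\boxtimes V_{m,\sigma})$. All these objects lie in the heart of the $t$-structure. So the compatibilities required in \S\ref{sss:H} are equalities between morphisms of sheaves, with no higher coherence data. They express compatibility with tensor products and with permutations. They hold away from $\Delta$, hence everywhere, since the sheaves have no $\Delta$-torsion. Thus $F$ is $\bH$-linear.

Since $T$ is affine over $B$, the category $\QCoh(T)$ is compactly generated by the pullbacks of the line bundles $\mathcal L_1\boxtimes\dots\boxtimes\mathcal L_r$. The functor $F$ sends such a pullback to
\begin{equation}\label{induced}
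\on{ind}\Bigl(\bigotimes_iR\Gamma(X,W_{i,\cP}\otimes\mathcal L_i)\Bigr).
\end{equation}
The complex in parentheses is perfect, because $X$ is proper. Perfect complexes on $\cU$ are compact \cite{DG}, and $\on{ind}$ is left adjoint to the continuous conservative forgetful functor. So \eqref{induced} is compact on each $\cU$. Hence $F^R$ is continuous on $\D(\cU)$.

Now let $r$ and the $W_i$ vary. By Lemma \ref{lm:generation}, the objects \eqref{induced} generate $\D(\cU)$. So the right adjoints are jointly conservative there. \qed

\section{Two facts about the moduli of bundles}\label{app:bun}

\subsection{The cotangent stack}

\begin{lm}\label{lm:good}
The stack $\Bun_K$ is very good if $g\ge2$, or if $K\subset K_{N_0}$ for an effective divisor $N_0\ne0$ with $g+\deg N_0\ge3$.

If $\Bun_K$ is very good, then the D-module induced from a family of vector bundles over a smooth base lies in degree $0$, is flat over the base, and is torsion-free over $\cO_{\Bun_K}$.
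\end{lm}

\begin{proof}
For $g\ge2$, the stack $\Bun_G$ is very good \cite[\S2.1]{BD}, and $\Bun_K\to\Bun_G$ is smooth and representable.

In the other case, let $\fn_\cP$ be the nilradical of the Harder--Narasimhan reduction of $\cP$. The stratum of $\cP$ has codimension $h^0(\fn_\cP\otimes\Omega_X)$. Infinitesimal automorphisms of the level structure lie in
$$H^0(\fg_\cP(-N_0))=H^0(\fn_\cP(-N_0)).$$
Suppose this space has dimension $n>0$. The multiplication map
$$H^0(\fn_\cP(-N_0))\otimes H^0(\Omega_X(N_0))\to H^0(\fn_\cP\otimes\Omega_X)$$
is injective in each variable separately, and $h^0(\Omega_X(N_0))=g-1+\deg N_0\ge2$. By Hopf's lemma on bilinear maps, its target has dimension at least $n+1$.

If $\Bun_K$ is very good, its derived cotangent stack is a classical local complete intersection, in which the part lying over points with finite automorphism group is dense \cite[\S1.1]{BD}. So $\Sym(T_{\Bun_K})$ lies in degree $0$ and is torsion-free. The last statement follows, since $\on{ind}(\cE)$ has a filtration with associated graded $\cE\otimes\Sym(T_{\Bun_K})$.
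\end{proof}

\subsection{Generators}

\begin{lm}\label{lm:generation}
The category $\QCoh(\cU)$ is generated by tensor products of the complexes $R\Gamma(X,W_\cP\otimes\mathcal L)$, for representations $W$ of $G$ and line bundles $\mathcal L$ on $X$.
\end{lm}

\begin{proof}
Let $W$ be faithful. For $m'\gg m\gg0$, the spaces $\Gamma(X,W_\cP(m))$ and $\Gamma(X,W_\cP(m'))$ form vector bundles on $\cU$. They define a map
$$\cU\to B(GL_a\times GL_{a'}).$$
This map is quasi-affine. Indeed, for $G=GL(W)$ and no level structure, this follows from Grothendieck's embedding of the Quot scheme into a Grassmannian. Moreover $\Bun_G\to\Bun_{GL(W)}$ is affine, and $\Bun_K\to\Bun_G$ is quasi-affine because $K/K_N$ is unipotent.

So $\QCoh(\cU)$ is generated by tensor products of these two bundles and their duals. By Serre duality, the duals are again of the stated form, up to a shift.
\end{proof}

\end{document}
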